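# Bounded variation of canonical heights in one-parameter families

Claude

*Autonomous unpublished manuscript*

**Abstract.** We sharpen Ingram's specialization theorem for canonical heights of polarized correspondences. For every path we replace the error term $o(h)$ by an explicit power saving. For paths defined over the base curve we prove that the specialized canonical height is a Weil height up to $O(1)$. This includes every section of every one-parameter family of polarized endomorphisms over $\overline{\mathbb Q}$, and so answers a question of Call and Silverman for polarized systems in all dimensions. We also prove that degenerating escape rates over $\overline{\mathbb Q}$ extend continuously, as expected by DeMarco and Okuyama.

## 1. Introduction

### The setting

Let $k=\overline{\mathbb Q}$, let $B$ be a smooth projective curve over $k$, and put $\mathbf K=k(B)$. Fix a Weil height $h_B\ge1$ attached to a divisor of degree one on $B$.

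Let $X$ be a projective variety of positive dimension over $\mathbf K$. Let $C\subset X\times X$ be a *correspondence*, that is, a subvariety whose projections $x,y:C\to X$ are finite and surjective. We assume that $C$ is *polarized*: $y^*L=\alpha x^*L$ for an ample $L\in\operatorname{Pic}(X)\otimes\mathbb R$ and a real $\alpha>1$.

A *path* is a sequence $P=(P_0,P_1,\dots)$ in $X(\overline{\mathbf K})$ with $(P_n,P_{n+1})\in C$ for all $n$. Ingram [I1, Theorem 1.1 and §4] constructed its canonical height
$$\hat h(P)=\lim_{n\to\infty}\alpha^{-n}h_L(P_n)=h_L(P_0)+O(1).$$
When $C$ is the graph of an endomorphism, paths are orbits and $\hat h$ is the Call–Silverman height.

The data spread out over a dense open set $U\subset B$, and the fibre over each $t\in U(k)$ has its own canonical height $\hat h_t$. Let $\tau$ be a place of $\overline{\mathbf K}$ above $t$, that is, a compatible choice of a point above $t$ on every finite cover of $B$. Then $P$ specializes to a path $P(\tau)$ in that fibre.

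We call $P$ *rational* if every $P_n$ lies in $X(\mathbf K)$, and then write $P(t)$ for $P(\tau)$. The orbit of a section under an endomorphism is always rational.

### Previous results

Ingram's specialization theorem [I1, Theorem 1.5] states that
$$\hat h_t(P(\tau))=\hat h(P)\,h_B(t)+o(h_B(t)).\tag{1.1}$$
For endomorphisms this is due to Call and Silverman [CS, Theorem 4.1]. They asked [CS, p. 184] whether $t\mapsto\hat h_t(P(t))$ is a Weil height up to $O(1)$, as Tate [T] had proved for elliptic surfaces. The best results known to me are the following.

* For general correspondences, the best estimate is (1.1).
* For general polarized endomorphisms, Ingram [I2] obtained the error term $O(h_B^{2/3})$, and $O(h_B^{1/2})$ when $B=\mathbb P^1$. For Wehler K3 surfaces over $\mathbb P^1$ he obtained $O(h_B^{1/2+\varepsilon})$.
* A bounded error is known for abelian varieties (see [Ca]), for polynomials and certain regular polynomial endomorphisms [I3, I4], and for special families of rational maps [GHT, GM, MY].
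* DeMarco and Mavraki [DM] proved a bounded error for maps of $\mathbb P^1$, provided the point lies in the Fatou set at every place of $\mathbf K$.

### New results

**Theorem A.** *For every rational path $P$ there is an $\mathbb R$-divisor $D$ on $B$, of degree $\hat h(P)$, such that*
$$\hat h_t(P(t))=h_D(t)+O(1)\qquad\text{for all }t\in U(k).$$
*In particular this holds for every section of every family of polarized endomorphisms over $U$.*

By Néron's estimate [L, Ch. 4, Proposition 5.4], the height attached to a divisor of degree zero is $O(h_B^{1/2})$. So for rational paths the error in (1.1) is $O(h_B^{1/2})$, and it is $O(1)$ when $B=\mathbb P^1$. These orders are optimal in general: on an elliptic base, changing the degree-one divisor can already change $h_B$ by a quantity of order $h_B^{1/2}$. Paths defined over a finite cover of $B$ are handled by base change.

The next result improves (1.1) with no additional hypothesis.

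**Theorem B.** *Let $q$ be the largest number of points in a geometric fibre of $x:C\to X$. For every path $P$, every $t\in U(k)$ and every $\tau$ above $t$,*
$$\hat h_t(P(\tau))=\hat h(P)\,h_B(t)+O\big(h_B(t)^{1-\delta}\big),\qquad \delta=\frac{\log\alpha}{2\log q+3\log\alpha}.$$
*The implied constant is independent of $t$ and $\tau$.*

The proof of Theorem A also gives local information.

**Theorem C.** *Let $F$ be a homogeneous lift of an endomorphism of $\mathbb P^N_{\mathbf K}$ of degree $d\ge2$, and let $a\in\mathbf K^{N+1}\setminus\{0\}$. For a place $v$ of $k$, and for $t\in B(\mathbb C_v)$ outside a fixed finite set, put*
$$G_v(t)=\lim_{n\to\infty} d^{-n}\log\|F_t^n(a(t))\|_v .$$
*There is an $\mathbb R$-divisor $D$ on $B$, with Weil function $\lambda_D$, such that $G_v-\lambda_{D,v}$ extends to a bounded continuous function on $B(\mathbb C_v)$ for every $v$. The sup norms of these functions are summable over the places of a number field of definition.*

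For $N=1$, continuity was known for polynomials [FG] and under the Fatou hypothesis [DM]. DeMarco and Okuyama [DO] showed that it can fail for families defined over $\mathbb C$, and stated the expectation that it always holds over $\overline{\mathbb Q}$.

The method also applies to some systems that are not polarized.

**Theorem D.** *Let $f$ be an automorphism of $X$ over $\mathbf K$. Suppose that $L^\pm\in\operatorname{Pic}(X)\otimes\mathbb R$ satisfy $f^*L^\pm=\alpha^{\pm1}L^\pm$, where $\alpha>1$ and $\alpha+\alpha^{-1}\in\mathbb Z$. Suppose also that $L^++L^-$ is a positive multiple of the class of an ample line bundle. Then the conclusion of Theorem A holds for the canonical heights $\hat h^\pm$ attached to $(f^{\pm1},L^\pm)$ and every point of $X(\mathbf K)$.*

This covers Silverman's heights on Wehler K3 surfaces [S], where $\alpha=7+4\sqrt3$.

I do not prove that $D$ has rational coefficients, and I do not claim that the exponent in Theorem B is optimal.

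### Method

Near a degenerate fibre, the local error term is a limit of functions $\alpha^{-n}\log\|\Phi_n\|$ with $\Phi_n$ analytic. The maximum principle bounds it above, so the problem is to bound it below.

At the degenerate parameter itself, the product formula and the nonnegativity of heights give a lower bound that is summable over all places. This use of the product formula is in the spirit of [JR], [MY] and [DM]. The new ingredient is a Harnack inequality (§3), which spreads that lower bound over a whole disc. Its constant is independent of the place, and it needs no information about how the orbit meets the indeterminacy locus.

Theorem B is proved separately. It uses the balancing argument of [I2] together with Habegger's explicit quasi-equivalence of heights [H].

## 2. Conventions

Let $\mathcal M$ be the set of absolute values on $k$ extending the standard ones on $\mathbb Q$. Write $\mathbb C_v$ for the completion of $k$ at $v$, and $\|\cdot\|_v$ for the maximum norm.

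We use Gubler's measure $\mu$ on $\mathcal M$; see [I1, §5]. It gives mass $[K_{v}:\mathbb Q_{v}]/[K:\mathbb Q]$ to the set of extensions of a place $v$ of a number field $K$. Thus
$$h([a])=\int\log\|a\|_v\,d\mu\ \ge 0,\qquad \int\log|\theta|_v\,d\mu=0$$
for $a\in k^{N+1}\setminus\{0\}$ and $\theta\in k^\times\otimes\mathbb R$. Here and below, $\log|\cdot|_v$ and orders of vanishing are extended $\mathbb R$-linearly.

An *$\mathcal M$-constant* is a function $c_v\ge0$ that depends only on $v|_{\mathbb Q}$ and vanishes above all but finitely many places of $\mathbb Q$. We write $O_v(1)$ for a quantity bounded in absolute value by an $\mathcal M$-constant.

For $b\in B(k)$ fix a Weil function $\lambda_{b,v}$ for the divisor $[b]$, and define $\lambda_{D,v}$ by linearity. We use the following standard facts [L, Ch. 10].

* The function $\lambda_{b,v}$ is continuous off $b$ and bounded below by $O_v(1)$.
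* If $\pi$ is a uniformizer at $b$, then $\lambda_{b,v}+\log|\pi|_v$ extends continuously to $b$.
* Off the support of $D$ we have $\int\lambda_{D,v}\,d\mu=h_D+O(1)$.
* If $D$ is the polar divisor of $w\in\mathbf K$, then $\lambda_{D,v}=\log^+|w|_v+O_v(1)$.

A *gauge* is a function
$$\Lambda_v(t)=\kappa_0\log^+|w(t)|_v+c_v,$$
where $w\in\mathbf K$ is nonconstant, $\kappa_0\ge0$, and $c_v$ is an $\mathcal M$-constant. If every pole of $f\in\mathbf K$ is a pole of $w$, then $f$ is integral over $k[w]$, so $\log^+|f|_v$ is bounded by a gauge built from $w$. Hence any finite sum of gauges is bounded by a gauge. So are $\big|\log\|a\|_v\big|$ and $\big|\log|\theta|_v\big|$, for $a\in\mathbf K^{N+1}\setminus\{0\}$ and $\theta\in\mathbf K^\times\otimes\mathbb R$.

The following is a form of the usual Nullstellensatz estimate in families.

**Lemma 2.1.** *Let $w\in\mathbf K$ be nonconstant, let $U$ be the complement of its poles, and let $Z\to U$ be proper. Let $(s_i)$ and $(s'_j)$ be two finite generating families of sections of a line bundle on $Z$. Then there is a gauge $\Lambda$, built from $w$, such that*
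$$\left|\log\frac{\max_i|s_i(z)|_v}{\max_j|s'_j(z)|_v}\right|\le\Lambda_v(t)$$
*for all $v$ and all $z\in Z(\mathbb C_v)$, where $t$ is the image of $z$ in $U$.*

*Proof.* The morphism $Z\to\mathbb P^{N'}_U$ defined by the $s'_j$ is proper, and $\mathcal O(U)$ is finite over $k[w]$. So on $\{s'_j\ne0\}$ the function $s_i/s'_j$ satisfies a monic equation whose coefficients are polynomials over $k$ in $w$ and the $s'_l/s'_j$.

Given $z$, choose $j$ with $|s'_j(z)|_v$ maximal. Then $\log^+|\cdot|_v$ of each coefficient at $z$ is bounded by a fixed gauge, and therefore so is that of each root. This gives one inequality. The other follows by symmetry. ∎

## 3. A Harnack inequality

In this section either $\Omega=\mathbb C$ and $0<R\le1/16$, or $\Omega=\mathbb C_p$ and $0<R\le1$. Radii of closed discs are taken in $|\Omega^\times|$.

**Proposition 3.1.** *Let $\alpha>1$, and let $\kappa\ge1$ be an integer. Let $g_n$ $(n\ge0)$ be real functions on $\{|z|<R\}\subset\Omega$, and let $g$ be a real function on $\{0<|z|<R\}$. Assume the following.*

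*(a) For every $n$ and every $r<R$, we have $\alpha^ng_n=\log\|\Phi\|+\mathrm{const}$ on $\{|z|\le r\}$, for some finite tuple $\Phi$ of analytic functions without common zero.*

*(b) For $0<|z|<R$ and all $n$,*
$$|g(z)|\le\kappa\log\frac1{|z|},\qquad |g(z)-g_n(z)|\le\kappa\alpha^{-n}\log\frac1{|z|}.$$

*Put $M(r)=\sup_{|z|=r}g(z)$. Then $M$ is nondecreasing and $\limsup_n g_n(0)\le M(r)$. Moreover, whenever $r<R$ and $0<|z|\le r^2$,*
$$M(r)-g(z)\le A\,\big(M(r)-M(|z|)\big),\qquad A=72\kappa\alpha.\tag{3.1}$$

*Proof.* Let $M_j(c,\rho)$ be the supremum of $g_j$ on the closed disc with centre $c$ and radius $\rho$. By (a), it equals the supremum on $|\zeta-c|=\rho$, and it is a convex function of $\log\rho$. Over $\mathbb C$ these are the maximum principle and Hadamard's three circles theorem. Over $\mathbb C_p$ they hold because the sup norm of $\sum c_i(\zeta-c)^i$, on either the disc or the circle, is $\max_i|c_i|\rho^i$.

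By (b), $M(r)=\lim_jM_j(0,r)$. This proves the first two assertions.

Now fix $z$ and $r$ as in (3.1), and put
$$s=\log(1/|z|),\qquad \omega=M(r)-g(z).$$
Then $\log(1/r)\le s/2$ and $0\le\omega\le2\kappa s$. We may assume $\omega>0$. Let $n\ge 0$ be least with $\alpha^n\omega\ge8\kappa s$. Then $n\ge1$, so
$$8\kappa s\le\alpha^n\omega<8\kappa\alpha s.\tag{3.2}$$

*Step 1: $g$ stays small on a disc whose radius is a fixed power of $|z|$.* Put
$$\psi=\alpha^n\big(g_n-M(r)\big)-\kappa s .$$
By (b) and the maximum principle, $\psi\le0$ on $\{|\zeta|\le r\}$. By (b) and (3.2), $\psi(z)\le-\alpha^n\omega\le-8\kappa s$. Using (a), write $e^\psi=c\|\Phi\|$ with $c>0$. Thus $c\|\Phi\|\le1$ on the disc, and $c\|\Phi(z)\|\le|z|^{8\kappa}$.

Let $\rho=|z|^{8\kappa+1}$ and suppose $|\zeta-z|\le\rho$. Over $\mathbb C$, Schwarz's lemma on the disc of radius $r/2$ about $z$ gives
$$c\|\Phi(\zeta)-\Phi(z)\|\le4\rho/r\le|z|^{8\kappa}.$$
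Hence $e^{\psi(\zeta)}\le2|z|^{8\kappa}\le|z|^{7\kappa}$. Over $\mathbb C_p$ we get $c\|\Phi(\zeta)-\Phi(z)\|\le\rho/r\le|z|^{8\kappa}$, and hence $e^{\psi(\zeta)}\le|z|^{8\kappa}$.

In both cases $\psi(\zeta)\le-7\kappa s$ and $|\zeta|\ge|z|^2$. So (b) gives
$$\alpha^n\big(g(\zeta)-M(r)\big)\le\psi(\zeta)+\kappa s+2\kappa s\le-4\kappa s .$$
By (3.2) we conclude that
$$g(\zeta)\le M(r)-\frac{\omega}{2\alpha}\qquad\text{for }|\zeta-z|\le\rho.\tag{3.3}$$

*Step 2: three circles about $z$.* Put $(r_1,r_2)=(2|z|,\,r/2)$ over $\mathbb C$, and $(r_1,r_2)=(|z|,\,r)$ over $\mathbb C_p$. Then $\rho<r_1<r_2$. The disc of radius $r_1$ about $z$ contains $\{|\zeta|\le|z|\}$. The disc of radius $r_2$ about $z$ lies in $\{|\zeta|\le r\}$.

We have $\log(r_2/r_1)\ge s/4$; over $\mathbb C$ this uses $s\ge\log256=4\log4$. We also have $\log(r_2/\rho)\le9\kappa s$. Therefore
$$\varepsilon:=\frac{\log(r_2/r_1)}{\log(r_2/\rho)}\ge\frac1{36\kappa}.$$
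By convexity, for every $j$,
$$M_j(0,|z|)\le M_j(z,r_1)\le\varepsilon M_j(z,\rho)+(1-\varepsilon)M_j(0,r).$$
On $\{|\zeta-z|\le\rho\}$ the $g_j$ converge uniformly to $g$. Letting $j\to\infty$ and using (3.3), we obtain
$$M(|z|)\le M(r)-\frac{\varepsilon\omega}{2\alpha}.$$
This implies (3.1). ∎

## 4. Limits of heights on a curve

Theorems A, C and D will follow from one statement, which involves no dynamics.

**Theorem 4.1.** *Let $\alpha>1$. For $n\ge0$ let $a_n\in\mathbf K^{N+1}\setminus\{0\}$ and $\theta_n\in\mathbf K^\times\otimes\mathbb R$. Let $\phi_n:B\to\mathbb P^N$ be the morphism defined by $a_n$, and put*
$$E_{n,v}=\alpha^{-n}\log\|a_n\|_v+\log|\theta_n|_v .$$
*Suppose there is a gauge $\Lambda$ such that, for all $n$ and $v$,*
$$|E_{n+1,v}-E_{n,v}|\le\alpha^{-n}\Lambda_v\tag{4.1}$$
*on $B(\mathbb C_v)$, outside a finite set that may depend on $n$.*

*Then there are a finite set $S\subset B(k)$, an $\mathbb R$-divisor $D$ supported on $S$, and an integrable function $\beta:\mathcal M\to[0,\infty]$ with the following properties.*

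1. *$\deg D=\lim_n\alpha^{-n}\deg\phi_n^*\mathcal O(1)$.*
2. *The $E_{n,v}$ extend continuously to $B(\mathbb C_v)\setminus S$. They converge there to a function $E_v$ with $|E_v-\lambda_{D,v}|\le\beta(v)$.*
3. *If $\beta(v)<\infty$, then $E_v-\lambda_{D,v}$ extends continuously to $B(\mathbb C_v)$. If all the $a_n$ and $\theta_n$ are defined over one number field, then $\beta(v)<\infty$ for every $v$.*
4. *$\lim_n\alpha^{-n}h(\phi_n(t))=h_D(t)+O(1)$ for $t\in B(k)\setminus S$.*

*Proof.* Enlarge $\Lambda$ so that also $|E_{0,v}|\le\Lambda_v$. Choose a finite set $S$ containing the poles of the function defining $\Lambda$, with $|S|>2\operatorname{genus}(B)$. By Riemann–Roch, some $w\in\mathbf K$ has polar divisor exactly $\sum_{b\in S}[b]$. Enlarging $\Lambda$ again, we may assume
$$\Lambda_v=\kappa_0\log^+|w|_v+c_v .$$
The function $u=1/w$ is a uniformizer at every point of $S$.

*Step 1: the divisor.* For $b\in B(k)$ put
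$$m_{n,b}=-\alpha^{-n}\operatorname{ord}_ba_n-\operatorname{ord}_b\theta_n,$$
where $\operatorname{ord}_ba_n$ is the least order of a coordinate of $a_n$. Let $\pi$ be a uniformizer at $b$. Then $E_{n,v}+m_{n,b}\log|\pi|_v$ extends continuously to $b$. Its value there is $\alpha^{-n}\log\|\tilde a\|_v+\log|\tilde\theta|_v$, where $\tilde a\in k^{N+1}$ represents $\phi_n(b)$ and $\tilde\theta\in k^\times\otimes\mathbb R$. Both $\tilde a$ and $\tilde\theta$ are independent of $v$. By the product formula,
$$\int\big(E_{n,v}+m_{n,b}\log|\pi|_v\big)(b)\,d\mu=\alpha^{-n}h(\phi_n(b))\ge0.\tag{4.2}$$

Divide (4.1) and the bound on $E_{0,v}$ by $\log(1/|\pi(t)|_v)$, and let $t\to b$. For $b\notin S$ this gives $m_{n,b}=0$ for all $n$. For $b\in S$ it gives
$$|m_{0,b}|\le\kappa_0,\qquad|m_{n+1,b}-m_{n,b}|\le\kappa_0\alpha^{-n}.\tag{4.3}$$
So $E_{n,v}$ is continuous on $B(\mathbb C_v)\setminus S$, and (4.1) holds on all of that set. The limit $E_v$ exists and is continuous there, and
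$$|E_{n,v}|,\ |E_v|\le\Big(1+\frac{\alpha}{\alpha-1}\Big)\Lambda_v.\tag{4.4}$$

Put $m_b=\lim_nm_{n,b}$ and $D=\sum_{b\in S}m_b[b]$. Since $\sum_bm_{n,b}=\alpha^{-n}\deg\phi_n^*\mathcal O(1)$, assertion 1 holds.

*Step 2: discs about $S$.* There are radii $R_v\le1$, with $\log(1/R_v)$ an $\mathcal M$-constant, such that:

* the set $\{|u|_v<R_v\}$ is a disjoint union of neighbourhoods $\Delta_{b,v}$ of the points $b\in S$;
* $u$ maps each $\Delta_{b,v}$ by an analytic isomorphism onto $\{|z|_v<R_v\}$;
* $\lambda_{b',v}=O_v(1)$ on $\Delta_{b,v}$ for $b'\in S\setminus\{b\}$.

To see this, take a number field over which $B$, $u$, the points of $S$ and their Weil functions are defined. At all but finitely many of its places, $u$ extends to a finite morphism from a smooth model of $B$ to $\mathbb P^1$, étale above the zero section, and each $\lambda_{b,v}$ is given by intersection with $b$ on that model. By Hensel's lemma we may there take $R_v=1$ and let $\Delta_{b,v}$ be the residue disc of $b$.

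At each of the remaining places, the inverse function theorem gives $|S|$ analytic sections of $u$ with disjoint images over a small disc. They exhaust the preimage of that disc because $\deg u=|S|$. The third property holds for a small enough disc by continuity.

We shrink the radii so that $\log(1/R_v)\ge c_v$ for all $v$, and $R_v\le1/16$ for archimedean $v$.

Each $\lambda_{b,v}$ is bounded below by $O_v(1)$, and $\sum_{b\in S}\lambda_{b,v}=\log^+|w|_v+O_v(1)$. Therefore
$$\lambda_{D,v}=-m_b\log|u|_v+O_v(1)\quad\text{on }\Delta_{b,v}\setminus\{b\}.\tag{4.5}$$
For the same reason, and by (4.4),
$$\lambda_{D,v}=O_v(1)\quad\text{and}\quad E_v=O_v(1)\qquad\text{where }|w|_v\le R_v^{-2}.\tag{4.6}$$

*Step 3: Proposition 3.1 applies, with one constant for all places.* Fix $b\in S$ and use the coordinate $z=u$ on $\Delta_{b,v}$. Put
$$g_{n,v}=E_{n,v}+m_{n,b}\log|z|_v,\qquad g_v=E_v+m_b\log|z|_v .$$
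On the punctured disc, $\Lambda_v\le(\kappa_0+1)\log(1/|z|_v)$. So (4.1), (4.3) and the bound on $E_{0,v}$ give
$$|g_{0,v}|\le(2\kappa_0+1)\log\frac1{|z|_v},\qquad|g_{n+1,v}-g_{n,v}|\le(2\kappa_0+1)\,\alpha^{-n}\log\frac1{|z|_v}.$$
Thus hypothesis (b) holds for any integer $\kappa\ge(2\kappa_0+1)\big(1+\frac\alpha{\alpha-1}\big)$. This $\kappa$ does not depend on $v$.

We now check (a). On a closed subdisc, each nonzero element of $\mathbf K$ is a rational function of $z$ times an analytic unit. Removing the common factor of the coordinates of $a_n$, we can write
$$\alpha^ng_{n,v}=\log\|\Phi\|_v+\sum_ie_i\log|z-z_i|_v+\sum_je'_j\log|\eta_j|_v .$$
Here $\Phi$ is analytic without common zero, the $z_i$ are distinct points of the subdisc, the $\eta_j$ are analytic units, and $e_i,e'_j\in\mathbb R$.

By Step 1, $g_{n,v}$ is continuous on the whole disc, so every $e_i$ is zero. For non-archimedean $v$ each $|\eta_j|_v$ is constant. For archimedean $v$ we absorb the analytic unit $\exp(\sum e'_j\log\eta_j)$ into $\Phi$. This proves (a).

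Write $M_v(r)=\sup_{|z|_v=r}g_v$.

*Step 4: the centre of the disc.* Put $\sigma_v=2\kappa\log(1/R_v)$, an $\mathcal M$-constant. On $|z|_v=r$, (b) gives $g_{n,v}\le2\kappa\log(1/r)$. Applying the maximum principle and letting $r\to R_v$, we find that $g_{n,v}\le\sigma_v$ on the whole disc. Hence also $g_v\le\sigma_v$.

The functions $v\mapsto\sigma_v-g_{n,v}(0)$ are therefore nonnegative, and they are measurable by Step 1. Put
$$\beta_b(v)=\liminf_{n\to\infty}\big(\sigma_v-g_{n,v}(0)\big).$$
Fatou's lemma and (4.2) give
$$\int\beta_b\,d\mu\le\int\sigma_v\,d\mu<\infty.\tag{4.7}$$
By Proposition 3.1, for every $r<R_v$,
$$\sigma_v-\beta_b(v)\le M_v(r)\le\sigma_v.\tag{4.8}$$

*Step 5: conclusion.* Let $0<|z|_v<R_v^2$, and choose $r<R_v$ with $|z|_v\le r^2$. By (3.1) and (4.8),
$$0\le\sigma_v-g_v(z)\le\big(\sigma_v-M_v(r)\big)+A\big(M_v(r)-M_v(|z|_v)\big)\le A\big(\sigma_v-M_v(|z|_v)\big)\le A\beta_b(v).$$
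Combining this with (4.5) and (4.6), we obtain on all of $B(\mathbb C_v)\setminus S$ the bound
$$|E_v-\lambda_{D,v}|\le\beta(v):=c'_v+A\sum_{b\in S}\beta_b(v),$$
where $c'_v$ is an $\mathcal M$-constant. By (4.7), $\beta$ is integrable. This proves assertion 2.

Suppose $\beta(v)<\infty$. By (4.8) and monotonicity, $M_v(r)$ decreases to a finite limit $\ell$ as $r\to0$. For $0<|z|_v\le r^2$, (3.1) gives
$$M_v(r)-A\big(M_v(r)-\ell\big)\le g_v(z)\le M_v(r).$$
So $g_v(z)\to\ell$ as $z\to0$, and $E_v-\lambda_{D,v}$ extends continuously to $b$.

If all the $a_n$ and $\theta_n$ are defined over one number field, enlarge it so that $u$ and the points of $S$ are too. Then $\beta(v)$ depends only on the restriction of $v$ to that field. Each place of that field has positive measure, so the integrable function $\beta$ is finite everywhere. This proves assertion 3.

Finally let $t\in B(k)\setminus S$. The function $v\mapsto\Lambda_v(t)$ is integrable. By (4.2) at $b=t$, (4.4) and dominated convergence,
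$$\lim_n\alpha^{-n}h(\phi_n(t))=\int E_v(t)\,d\mu .$$
This differs from $\int\lambda_{D,v}(t)\,d\mu=h_D(t)+O(1)$ by at most $\int\beta\,d\mu$. This proves assertion 4. ∎

## 5. Proofs of Theorems A, C and D

### Reduction to a very ample polarization

This reduction is used for both Theorem A and Theorem B.

We may shrink $U$ freely. Indeed, for a fixed $t$ we have $\hat h_t(P(\tau))=h_{L_t}(P_0(\tau))+O_t(1)$, and $P_0(\tau)$ takes finitely many values as $\tau$ varies above $t$.

Let $m=\dim X$. Taking top self-intersections in $y^*L=\alpha x^*L$ gives $\deg y=\alpha^m\deg x$. So $\alpha^m=d/e$ for some positive integers $d,e$.

Let $Z$ be the projective $\mathbf K$-scheme of paths with $m$ edges, and let $x',y':Z\to X$ be its endpoint maps. Then $y'^*L=\alpha^mx'^*L$. Hence $L\in W\otimes\mathbb R$ for a finite-dimensional subspace $W$ of
$$\ker\big(e\,y'^*-d\,x'^*:\operatorname{Pic}(X)\otimes\mathbb Q\to\operatorname{Pic}(Z)\otimes\mathbb Q\big).$$
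Ampleness is an open condition, so $L$ is a real linear combination of ample classes in $W$. After scaling, these are classes of very ample line bundles $H$ with $y'^*H^{\otimes e}\cong x'^*H^{\otimes d}$.

The limits defining $\hat h$ and $\hat h_t$ are linear in $L$. They are unchanged if we replace $(P_n)$ by $(P_{mn})$ and $\alpha$ by $\alpha^m$. Replacing $(\alpha,q)$ by $(\alpha^m,q^m)$ does not change $\delta$. So it suffices to treat the following situation.

* $X\subset\mathbb P^N_{\mathbf K}$, $L=\mathcal O(1)$ and $\alpha=d/e$.
* $Z$ is a projective $\mathbf K$-scheme with morphisms $x,y:Z\to X$ such that $y^*L^{\otimes e}\cong x^*L^{\otimes d}$.
* $P_n=x(z_n)$ and $P_{n+1}=y(z_n)$ with $z_n\in Z(\overline{\mathbf K})$. If $P$ is rational then $z_n\in Z(\mathbf K)$.
* $[\mathbf K(P_n):\mathbf K]\le q^n\,[\mathbf K(P_0):\mathbf K]$.
* $X$, $Z$, $x$, $y$ and the isomorphism are spread out over $U$, which is the complement of the poles of a nonconstant $w\in\mathbf K$.

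Let $\xi_0,\dots,\xi_N$ be the coordinates on $\mathbb P^N$. The families $(x^*\xi_i^d)$ and $(y^*\xi_i^e)$ generate the same line bundle on $Z$. Let $\Lambda$ be the gauge that Lemma 2.1 attaches to them.

### Proof of Theorem A

Choose coordinates $a_n\in\mathbf K^{N+1}$ for $P_n$. Trivialize the fibre of the line bundle at $z_n$ so that the first family of sections takes the values $(a_{n,i}^d)_i$. The second then takes the values $(\rho_na_{n+1,i}^e)_i$ for some $\rho_n\in\mathbf K^\times$. Lemma 2.1, applied at $z_n(t)$, gives
$$\Big|e\log\|a_{n+1}(t)\|_v-d\log\|a_n(t)\|_v+\log|\rho_n(t)|_v\Big|\le\Lambda_v(t)\tag{5.1}$$
outside a finite set of $t$. The gauge is independent of $n$.

Put $\theta_n=\prod_{j<n}\rho_j^{1/(e\alpha^{j+1})}$. Then $E_{n+1,v}-E_{n,v}$ is $1/(e\alpha^{n+1})$ times the expression inside the absolute value in (5.1). So (4.1) holds.

By definition, $\hat h(P)=\lim\alpha^{-n}\deg\phi_n^*\mathcal O(1)$ and $\hat h_t(P(t))=\lim\alpha^{-n}h(\phi_n(t))$. Theorem A is therefore assertions 1 and 4 of Theorem 4.1. ∎

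### Proof of Theorem C

For a small enough $U$, apply Lemma 2.1 to $\mathbb P^N_U$ and the generating families $(F_i)$ and $(\xi_i^d)$ of $\mathcal O(d)$. This gives (4.1) for $\alpha=d$, $a_n=F^n(a)$ and $\theta_n=1$. These data are defined over one number field, and $E_v=G_v$. Now apply assertions 2 and 3 of Theorem 4.1. ∎

### Proof of Theorem D

By symmetry it suffices to treat $\hat h^+$. Put $m=\alpha+\alpha^{-1}$ and $H=L^++L^-$. Then $(f^2)^*H+H=m\,f^*H$. After scaling, $H=\mathcal O(1)$ for an embedding $X\subset\mathbb P^N_{\mathbf K}$, and this relation is an isomorphism of line bundles.

Let $a_n$ be coordinates of the $n$th iterate of the given point, and put $\ell_n=\log\|a_n\|_v$. Apply Lemma 2.1 to the families $\big(\xi_j\cdot(f^2)^*\xi_i\big)$ and $(f^*\xi_i^m)$. As in (5.1), we obtain $r_n\in\mathbf K^\times$ and one gauge $\Lambda$ with
$$\big|\ell_{n+2}-m\ell_{n+1}+\ell_n+\log|r_n|_v\big|\le\Lambda_v .$$

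Define $\rho_0=1$, $\rho_{n+1}=r_n\rho_n^{1/\alpha}$, and $\gamma_n=\ell_{n+1}-\alpha\ell_n+\log|\rho_n|_v$. The last inequality says that $|\gamma_{n+1}-\alpha^{-1}\gamma_n|\le\Lambda_v$. So $|\gamma_n|\le|\gamma_0|+\frac{\alpha}{\alpha-1}\Lambda_v$, which is bounded by a gauge independent of $n$. Hence (4.1) holds with $\theta_n=\prod_{j<n}\rho_j^{1/\alpha^{j+1}}$.

On the generic fibre, and on each fibre over $U$, we have $h_H=\hat h^++\hat h^-+O(1)$. Therefore $\lim\alpha^{-n}h_H\circ f^n=\hat h^+$, and Theorem 4.1 finishes the proof. ∎

## 6. Proof of Theorem B

For a polynomial or a tuple of polynomials, $h$ denotes the projective height of the vector of coefficients. We use the following result.

**Theorem** (Habegger [H, Theorem 1]). *Let $\Pi\in k[W,Y]$ be irreducible, with $d_1=\deg_W\Pi\ge1$ and $d_2=\deg_Y\Pi\ge1$. If $a,b\in k$ and $\Pi(a,b)=0$, then*
$$\left|\frac{h(a)}{d_2}-\frac{h(b)}{d_1}\right|\le c(\Pi)\max\left\{\frac{h(a)}{d_2},\frac{h(b)}{d_1}\right\}^{1/2},$$
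*where*
$$c(\Pi)=5\Big(\log\big(2^{\min(d_1,d_2)}(d_1+1)(d_2+1)\big)+h(\Pi)\Big)^{1/2}.$$

Two lemmas convert this into a statement about maps to $\mathbb P^N$.

**Lemma 6.1.** *Let $\mathbf f=(f_0,\dots,f_r)$ be polynomials in $k[Y]$ of degree at most $m$, without common zero. For each prime $\ell$ let $\zeta_\ell$ be a primitive $\ell$th root of unity. Then*
$$\liminf_{\ell\to\infty}h\big([\mathbf f(\zeta_\ell)]\big)\ge h(\mathbf f)-m\log2 .$$

*Proof.* Let $K$ be a number field containing the coefficients, and let $\|\mathbf f\|_v$ be their largest absolute value at $v$.

At all but finitely many finite places of $K$, the $f_i$ are integral and satisfy an integral Bézout relation. Above these places $\|\mathbf f(\zeta_\ell)\|_v=1=\|\mathbf f\|_v$ for every $\ell$.

Above each remaining finite place, the reduction of $\zeta_\ell$ has order $\ell$ once $\ell$ is large. So for large $\ell$ it is not a root of the reduction of any nonzero $f_i$ scaled to have norm one. Again $\|\mathbf f(\zeta_\ell)\|_v=\|\mathbf f\|_v$.

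For large $\ell$ we have $[K(\zeta_\ell):K]=\ell-1$. The contribution above an archimedean place $v$ of $K$ is then the average of the continuous function $\log\|\mathbf f(\cdot)\|_v$ over the primitive $\ell$th roots of unity. This converges to its mean over the unit circle. That mean is at least the logarithmic Mahler measure of each $f_i$, and hence at least $\log\|\mathbf f\|_v-m\log2$. Summing over the places proves the lemma. ∎

**Lemma 6.2.** *Let $V$ be a smooth projective curve over $k$, let $w:V\to\mathbb P^1$ have degree $Q\ge1$, and let $\phi:V\to\mathbb P^N$ be a morphism. Put $\nu=\deg\phi^*\mathcal O(1)/Q$. Suppose that $T\ge\max(1,\nu)$ and that*
$$h(\phi(s))\le T\big(1+h(w(s))\big)$$
*for all $s\in V(k)$ with $w(s)\neq\infty$. Then for all such $s$,*
$$\big|h(\phi(s))-\nu\,h(w(s))\big|\ll_N Q\,T^{3/2}\big(1+h(w(s))\big)^{1/2}.$$

*Proof.* If $\phi$ is constant, the hypothesis at a point with $w=1$ shows that its value has height at most $T$, and we are done. So assume $\phi$ is nonconstant.

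Fix $s$. Let $\varphi_i=\phi^*\xi_i$, numbered so that $\varphi_0(s)\ne0$. For a large prime $\ell$ put
$$f=\sum_{i=0}^N\zeta_\ell^{\,i}\,\varphi_i/\varphi_0\in k(V).$$
At each of the finitely many zeros of $\varphi_0$, the polynomial $\sum\varphi_iY^i$ is nonzero, so for large $\ell$ it does not vanish at $\zeta_\ell$. Thus $\deg f=\nu Q$.

By the triangle inequality, $h(f(s'))\le h(\phi(s'))+\log(N+1)$ for all $s'\in V(k)$. At our fixed point $s$, apply Lemma 6.1 to the pair $\big(1,\sum_i(\varphi_i/\varphi_0)(s)\,Y^i\big)$. It gives $h(f(s))\ge h(\phi(s))-N\log2-1$ for large $\ell$. Fixing such an $\ell$, we have
$$h(f(s))=h(\phi(s))+O_N(1).\tag{6.1}$$

Let $\Pi\in k[W,Y]$ be irreducible with $\Pi(w,f)=0$. Its partial degrees are $d_1=[k(w,f):k(f)]$ and $d_2=[k(w,f):k(w)]$. So $d_2\le Q$ and $d_1=\nu d_2\le QT$.

Next we bound $h(\Pi)$. For all but finitely many roots of unity $\zeta$, the polynomial $\Pi(\zeta,Y)$ has degree $d_2$, and its roots are values $f(s')$ with $w(s')=\zeta$. Each such root has height at most $T+\log(N+1)$. Therefore
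$$h\big(\Pi(\zeta,Y)\big)\le d_2\big(T+\log(N+1)+\log2\big).$$
Since $\Pi$ is irreducible, its coefficients as a polynomial in $Y$ have no common zero. Lemma 6.1 now gives
$$h(\Pi)\le d_2\big(T+\log(2N+2)\big)+d_1\log2\ll_NQT .$$
So $c(\Pi)\ll_N(QT)^{1/2}$, uniformly in $s$ and $\ell$.

Apply Habegger's theorem at $(w(s),f(s))$ and multiply by $d_1$:
$$\big|\nu h(w(s))-h(f(s))\big|\le c(\Pi)\,d_1^{1/2}\max\{\nu h(w(s)),\,h(f(s))\}^{1/2}\ll_NQT\cdot T^{1/2}\big(1+h(w(s))\big)^{1/2}.$$
Together with (6.1), this proves the lemma. ∎

*Proof of Theorem B.* We work in the reduced situation of §5. Put $\mathsf H=1+h(w(t))$. All implied constants below are independent of $n$, $t$ and $\tau$.

Integrating the bound of Lemma 2.1 over $\mathcal M$ gives
$$\big|h(y(z))-\alpha\,h(x(z))\big|\ll\mathsf H\qquad\text{for }t\in U(k),\ z\in Z_t(k).$$
Also $h(P_0(\tau))\ll\mathsf H$, because $P_0$ is defined on a fixed finite cover of $B$. Tate's telescoping argument gives
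$$\big|\hat h_t(P(\tau))-\alpha^{-n}h(P_n(\tau))\big|\ll\alpha^{-n}\mathsf H,\qquad h(P_n(\tau))\ll\alpha^n\mathsf H.\tag{6.2}$$

Let $V_n\to B$ be the cover with function field $\mathbf K(P_n)$, and let $\phi_n:V_n\to\mathbb P^N$ be the morphism defined by $P_n$. The function field height of $P_n$ is
$$\nu_n=\frac{\deg\phi_n^*\mathcal O(1)}{[\mathbf K(P_n):\mathbf K]}.$$
The same telescoping argument over $\mathbf K$ gives
$$|\hat h(P)-\alpha^{-n}\nu_n|\ll\alpha^{-n},\qquad\nu_n\ll\alpha^n.\tag{6.3}$$

Apply Lemma 6.2 to $V_n$, $\phi_n$ and the pullback of $w$. Here $Q\ll q^n$ and $\nu=\nu_n/\deg w$. Every point of $V_n$ with $w\ne\infty$ lies above $U$ and comes from some $\tau$. So (6.2) and (6.3) allow us to take $T\ll\alpha^n$. Writing $h_w(t)=h(w(t))/\deg w$, we obtain
$$\big|h(P_n(\tau))-\nu_nh_w(t)\big|\ll q^n\alpha^{3n/2}\,\mathsf H^{1/2}.$$
Combining this with (6.2) and (6.3) gives, for every $n\ge0$,
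$$\big|\hat h_t(P(\tau))-\hat h(P)h_w(t)\big|\ll\alpha^{-n}\Big(\mathsf H+(q^2\alpha^3)^{n/2}\,\mathsf H^{1/2}\Big).$$

Take $n=\lfloor\log\mathsf H/\log(q^2\alpha^3)\rfloor$. Then the bracket is at most $2\mathsf H$, and $\alpha^{-n}\le\alpha\mathsf H^{-\delta}$. So the right side is $O(\mathsf H^{1-\delta})$.

Finally, $\mathsf H\asymp h_B(t)$, and $h_w=h_B+O(h_B^{1/2})$ by Néron's estimate. Since $\delta\le1/3$, the theorem follows. ∎
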